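\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{An inverse theorem for subsequence sums in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{1}

Let $S$ be a sequence over an abelian group $G$, and let $\Sigma_0(S)$ be the set of its subsums, the empty sum included. Inverse zero-sum theory asks what prevents a long sequence from representing a given element. Over cyclic groups, long zero-sum free sequences come from small positive integers \cite{SC,Yu}. Over groups of rank two, the extremal sequences are known through Property {\bf B}, by work of Gao, Geroldinger and Grynkiewicz \cite{GGG}, Schmid \cite{Sc} and Reiher \cite{Re}. We prove an inverse theorem which holds over every abelian group and whose constants do not depend on the rank. It says that, after few terms are removed, the only obstruction is a convex one of small dimension.

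\medskip
{\bf Theorem.} {\it Let $G$ be an abelian group, $S=g_1\cdot\ldots\cdot g_l$ a sequence over $G$, $0<\eps\le 1/10$ and $k>\eps^{-11}$. Then there are $J\subset[1,l]$, an integer $d\ge0$ and vectors $u_i\in\Z^d$ $(i\in J)$ with the following properties.
\begin{itemize}
\item[(a)] Let $\Gamma\subset G\oplus\Z^d$ be the group generated by the $(g_i,u_i)$. Every $(g,u)\in\Gamma$ with
\[
u\in\sum_{i\in J}[\eps,1-\eps]\,u_i\subset\R^d
\]
lies in $\Sigma_0\bigl(\prod_{i\in J}(g_i,u_i)\bigr)$.

\smallskip
\item[(b)] Every proper subspace $W\subset\R^d$ omits more than $k\codim W$ of the $u_i$.

\smallskip
\item[(c)] We have
\[
d+\frac{l-|J|}{k}\ \le\ \frac{\log|\Sigma_0(S)|}{(1-\eps)\log(\eps^{11}k)}\,.
\]
\end{itemize}}

\medskip
Every subsum of the lifted sequence is a point of $\Gamma$ lying over the zonotope $\sum[0,1]u_i$. Thus (a) determines the subsums of the remaining terms, apart from a boundary layer of relative width $\eps$. In particular, if $S$ is zero-sum free, then the zonotope in (a) contains no nonzero point of the lattice $\{u\mid(0,u)\in\Gamma\}$. For $\eps=1/\log k$, the bound in (c) is $(1+o(1))\log|\Sigma_0(S)|/\log k$, and this is best possible (Remark \ref{sharp}). The Theorem has content as soon as $|\Sigma_0(S)|\le e^{cl}$, where $c>0$ depends only on $\eps$.

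Earlier theorems of this kind concern bounded dimension. Szemer\'edi and Vu \cite{SV} and Conlon, Fox and Pham \cite{CFP} find progressions among the subset sums of sets of integers of polynomial density, with a loss depending on the dimension. Nguyen and Vu \cite{NV} treat groups of prime order. Lattice polytopes govern long sequences over $C_n^r$ in the work of Zakharov \cite{Za} (for prime $n$) and of Gao, Geroldinger, Wang and Zeng \cite{GGWZ}, where $r$ is fixed and $n\to\infty$.

The sharp constant in (c) has the following consequences. Here $\mathsf D(G)$ is the Davenport constant and $\mathsf k(G)$ is the little cross number.

\medskip
{\bf Corollary.} {\it There are absolute constants $C$ and $n_0$ such that the following statements hold for all integers $n\ge n_0$, with $\delta=C\log\log n/\log n$.
\begin{enumerate}
\item Let $S$ be a sequence of elements of order at most $n$, and let $H$ be the stabilizer of $\Sigma_0(S)$. If $t$ terms of $S$ lie outside $H$, then
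\[
|\Sigma_0(S)|\ge|H|\,n^{(1-\delta)t/n}.
\]
If $S$ is zero-sum free, then $|\Sigma_0(S)|\ge n^{(1-\delta)|S|/n}$.

\smallskip
\item Every finite abelian group $G$ of exponent $n$ satisfies
\[
\mathsf D(G)\le(1+\delta)\,n\,\frac{\log|G|}{\log n}\,.
\]

\item In a minimal zero-sum sequence over $C_n^r$ of length at least $r(n-1)+1$, all but at most $\delta rn$ terms have order $n$.

\smallskip
\item If $G=C_{p_1}\oplus\ldots\oplus C_{p_s}$ with primes $p_j\ge n$, not necessarily distinct, then $(1-\delta)s\le\mathsf k(G)\le(1+\delta)s$.
\end{enumerate}}

\medskip
In 1, Kneser's Theorem gives only the linear bound $|H|(t+1)$. The sequences $(e_1\cdot\ldots\cdot e_r)^{n-1}$ over $C_n^r$ show that 1 and 2 are asymptotically sharp. Statement 2 saves a factor $\log n$ in the bound $n(1+\log(|G|/n))$ of van Emde Boas and Kruyswijk \cite{EK}. For large $n$ it also improves Wang's bound $\frac{16}{5}rn$ for groups of rank $r$ \cite{Wa}, because $|G|\le n^r$. Some error term is necessary, since $\mathsf D(C_n^r)>r(n-1)+1$ whenever $n$ is not a prime power and $r$ is large \cite{GGWZ}. Statement 4 confirms, asymptotically and uniformly in $s$, the value conjectured by Krause and Zahlten \cite{KZ} for these groups. All our results are asymptotic: they give neither an exact Davenport constant nor an exact list of extremal sequences.

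The proof attaches to each sequence a number $\rho(S)\in[1,|\Sigma_0(S)|]$, defined by minimizing a functional over valuations on a complex torus. Section \ref{2} lists the results that we quote, and Section \ref{3} proves four auxiliary lemmas. In Section \ref{4}, the symmetry group of a minimizer yields the vectors $u_i$, and Nadel's vanishing theorem yields (a). In Section \ref{5}, we bound the growth of $\rho$ when terms are added, which gives (b) and (c). The Corollary is derived in Section \ref{6}.

Several ideas come from the theory of K-stability. The functional is a finite-level analogue of the invariant $\tilde\beta$ of Han and Li \cite{HL}, and our divisors are weighted forms of the basis type divisors of Fujita and Odaka \cite{FO}. The use of the summation formula to obtain uniqueness follows Xu and Zhuang \cite{XZ}, and CLAIM B is modelled on Zhuang's product theorem \cite{Zh}. Producing sections from isolated singularities is the standard method for Fujita's freeness conjecture; see \cite[Section 10.4]{La} and the recent solution \cite{OA}.

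\section{Preliminaries}\label{2}

For sequences we use the notation of \cite{GGG}. A {\it sequence} $S=g_1\cdot\ldots\cdot g_l$ over $G$ is a finite unordered list of elements, $|S|=l$ is its length and $\sigma(S)$ is its sum. For $J\subset[1,l]$ we put $S_J=\prod_{i\in J}g_i$, so that $\Sigma_0(S)=\{\sigma(S_J)\mid J\subset[1,l]\}$. Intervals of indices are discrete, all other intervals are real, and logarithms are natural.

We call $S$ {\it zero-sum free} if $\sigma(S_J)\ne0$ for all $J\ne\emptyset$. A {\it minimal zero-sum sequence} is a nonempty sequence with sum zero whose proper subsequences are zero-sum free. For finite $G$, the maxima of $|S|$ and of $\sum_i1/\ord(g_i)$ over all zero-sum free $S$ are $\mathsf D(G)-1$ and $\mathsf k(G)$, respectively.

The {\it base polytope} of a finite spanning family $(u_i)_{i\in I}$ in $\R^d$ is the convex hull in $\R^I$ of the indicator vectors of those subfamilies which are bases. The coordinates of each of its points have sum $d$.

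\begin{lemma}\label{cover}
Let $(u_i)_{i\in I}$ be a finite family in $\Z^d$, let $\omega_i>0$, and suppose that $\sum_{u_i\notin W}\omega_i\ge\codim W$ for every proper subspace $W\subset\R^d$.
\begin{enumerate}
\item The base polytope contains a point $c$ with $c_i\le\omega_i$ for all $i$.
\item If all the assumed inequalities are strict, then $\sum[0,\omega_i]u_i+\sum\Z u_i=\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. This is the fractional form of Edmonds' base packing theorem \cite{Ed}.

2. See the covering lemma in \cite[Section 4.1]{GGWZ}, applied in a basis of the lattice $\sum\Z u_i$. Its proof also contains a proof of 1.
\end{proof}

Let $X\cong(\C^*)^m$ be a torus with identity $\one$. We denote by $\V(X)$ the set of quasi-monomial valuations of $\C(X)$ which are nonnegative on the local ring $\mathcal O_{X,\one}$, the trivial valuation included. The centre of $v\in\V(X)$ is thus a closed subvariety through $\one$, and $v$ vanishes on monomials. We write $A(v)$ for the log discrepancy.

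An effective $\R$-divisor $D$ is {\it log canonical at} $\one$ if $v(D)\le A(v)$ for all $v\in\V(X)$. It is {\it klt at} $\one$ if the inequality is strict for all nontrivial $v$, or equivalently, if the multiplier ideal $\mathcal J(D)$ is trivial at $\one$. Both conditions are open, and both can be checked after a smooth surjective pullback. For these notions and for the next lemma, see \cite[Sections 3--5]{JM} and \cite[Chapter 9]{La}.

\begin{lemma}\label{val}
Let $v\in\V(X)$.
\begin{enumerate}
\item Let $X'\to X$ be proper and birational with $X'$ smooth, and let $\Delta$ be a reduced divisor with simple normal crossings near the generic point of the centre of $v$ on $X'$. Then $A(v)\ge v(K_{X'/X}+\Delta)$, with equality if $v$ is monomial with respect to $\Delta$. A pair $(X',\Delta)$ of the latter kind exists above any given model.
\item The restriction of $v$ to a finitely generated subfield is quasi-monomial.
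\end{enumerate}
\end{lemma}

Item 2 holds because the quasi-monomial valuations are exactly those with equality in Abhyankar's inequality. We also need two theorems on multiplier ideals.

\begin{theorem}\label{mult}\
\begin{enumerate}
\item Let $Y$ be a smooth complex projective variety, $L$ an integral divisor and $\Delta$ an effective $\Q$-divisor such that $L-\Delta$ is nef and big. Then $H^1\bigl(Y,\mathcal O_Y(K_Y+L)\otimes\mathcal J(\Delta)\bigr)=0$.
\item For nonzero ideals $\mathfrak a_1,\ldots,\mathfrak a_s$ on a smooth complex variety and real $c>0$,
\[
\mathcal J\bigl((\mathfrak a_1+\ldots+\mathfrak a_s)^c\bigr)=\sum_{\lambda_1+\ldots+\lambda_s=c,\ \lambda_j\ge0}\mathcal J(\mathfrak a_1^{\lambda_1}\cdots\mathfrak a_s^{\lambda_s}).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
1. This is Nadel's theorem \cite[Theorem 9.4.8]{La}.

2. See \cite{Ta} for two summands and \cite{JoM} for the general case.
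\end{proof}

\section{Preparatory Results}\label{3}

We begin with two lemmas on valuations.

\begin{lemma}\label{restrict}
Let $X\to Y$ be a surjective homomorphism of tori, let $v\in\V(X)$, and let $w$ be the restriction of $v$ to $\C(Y)$. Then $w\in\V(Y)$ and $A(w)\le A(v)$. If $X=Y\times\C^*$ with last coordinate $z$, then
\[
v(z-c)\le A(v)-A(w)\qquad\text{for all}\quad c\in\C(Y).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{val}, we have $w\in\V(Y)$, and $w$ is monomial on some pair $(Y',\Delta)$. As $X\to Y$ is smooth, $X'=X\times_YY'$ is a smooth model of $X$. Moreover, $K_{X'/X}$ is the pullback of $K_{Y'/Y}$, and the pullback of $\Delta$ has simple normal crossings. Lemma \ref{val}.1 gives $A(v)\ge w(K_{Y'/Y}+\Delta)=A(w)$.

For the second assertion we may assume that $w(c)\ge0$, since otherwise $v(z-c)<0$. Choose $Y'$ so that $c$ defines a morphism $Y'\to\mathbb P^1$. Then $c$ is regular near the generic point of the centre of $w$. Over such a neighbourhood, $\Delta\times\C^*$ and the graph $\{z=c\}$ together have simple normal crossings. Hence $A(v)\ge A(w)+v(z-c)$.
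\end{proof}

\begin{lemma}\label{add}
Let $f_1,\ldots,f_s$ be nonzero regular functions on a torus $X$, let $v,v'\in\V(X)$, and let $\eta>0$. Then there is $w\in\V(X)$ with
\[
A(w)\le A(v)+A(v')\quad\text{and}\quad w(f_j)\ge v(f_j)+v'(f_j)-\eta\quad\text{for all } j.
\]
\end{lemma}

\begin{proof}
Put $a_j=v(f_j)+v'(f_j)$ and discard the $f_j$ with $a_j=0$. If none remains, the trivial valuation will do. Otherwise choose positive rationals $b_j\in[a_j-\eta,a_j]$ and an integer $m\ge1$ such that all $m/b_j$ are integers. Let $\mathfrak a$ be the ideal generated by the $f_j^{m/b_j}$, and put $c=(A(v)+A(v'))/m>0$.

Suppose that $\mathcal J(\mathfrak a^c)$ is trivial at $\one$. By Theorem \ref{mult}.2, some divisor $D=\sum\lambda_j(m/b_j)\dv f_j$ with $\lambda_j\ge 0$ and $\sum\lambda_j=c$ is klt at $\one$. Then
\[
mc\le v(D)+v'(D)<A(v)+A(v')=mc,
\]
a contradiction. Hence some divisorial $w\in\V(X)$ satisfies $A(w)\le c\,w(\mathfrak a)$. It remains to scale $w$ so that $w(\mathfrak a)=m$.
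\end{proof}

The next lemma turns a singularity into a lattice point. We write $\Newt(f)$ for the Newton polytope of a Laurent polynomial $f$.

\begin{lemma}\label{toric}
Let $Y=(\C^*)^m$ with $m\ge1$, let $f_1,\ldots,f_s$ be nonzero Laurent polynomials, and let $D=\sum c_j\dv f_j$ with real $c_j>0$. Suppose that $D$ is log canonical at $\one$, and that $w(D)=A(w)$ for some $w\in\V(Y)$ with centre $\{\one\}$. Then every translate of $P=\sum c_j\Newt(f_j)$ meets $\Z^m$.
\end{lemma}

\begin{proof}
As $P$ is compact, it suffices to find a lattice point in an arbitrary open neighbourhood $\Omega$ of the given translate.

Let $\mathfrak m=(z_1-1,\ldots,z_m-1)$, so that $w(\mathfrak m)>0$. Choose positive rationals $c_j'<c_j$ and $c_0'<1$ with
\[
c_0'\,w(\mathfrak m)\ge\sum_{j\ge1}(c_j-c_j')w(f_j).
\]
Here $c_0'$ and the $c_j-c_j'$ may be taken arbitrarily small. Let $f_0$ be a general linear combination of the $z_i-1$, and put $D'=\sum_{j\ge0}c_j'\dv f_j$. Then $w(D')\ge A(w)$, so $D'$ is not klt at $\one$. On the other hand, $\sum_{j\ge1}c_j'\dv f_j$ is klt near $\one$. By Bertini's theorem on a log resolution, $D'$ is therefore klt on a punctured neighbourhood of $\one$.

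We can choose the $c_j'$, a rational $t>0$ and $b\in\Q^m$ such that
\[
P'=\sum_{j\ge0}c_j'\Newt(f_j)+[0,t]^m+b\ \subset\ \Omega .
\]
Let $\overline Y$ be a smooth projective toric variety whose fan refines the normal fan of $P'$ (see \cite{Fu}). Let $\nu$ run over its primitive ray generators, with boundary divisors $B_\nu$. For a polytope $Q$ put
\[
L_Q=-\sum_\nu\min_{x\in Q}\langle x,\nu\rangle\,B_\nu .
\]
This is additive in $Q$, and the closure of $\dv f_j$ is linearly equivalent to $L_{\Newt(f_j)}$. Put $L=\lceil L_{P'}\rceil$ and $\Delta=\overline{D'}+L-L_{P'}$. Then $\Delta$ is effective, and $L-\Delta\sim_{\Q}L_{[0,t]^m}$ is nef and big.

The point $\one$ is isolated in the zero set of $\mathcal J(\Delta)$. Thus, by Theorem \ref{mult}.1, the divisor $K_{\overline Y}+L=L-\sum B_\nu$ has a section which does not vanish at $\one$. Hence it has a monomial section $z^y$. This means that $\langle y,\nu\rangle\ge\lfloor\min_{x\in P'}\langle x,\nu\rangle\rfloor+1$ for all $\nu$, and so $y\in P'$.
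\end{proof}

The last lemma is the source of the sharp constant. The normalization at the start of its proof is an approximate form of Barthe's \cite{Ba}. For symmetric matrices, $P\preceq Q$ means that $Q-P$ is positive semidefinite.

\begin{lemma}\label{walk}
Let $0<\eps\le1/10$ and $0<\vartheta\le1$. Let $u_1,\ldots,u_s$ span $\R^d$, where $d\ge1$, and let $\omega_1,\ldots,\omega_s>0$ be such that $\omega/\vartheta$ lies in their base polytope. Then, after renumbering, there are functions $b_t\colon\R^d\to[-\eps^2/10,\eps^2/10]$ such that
\[
\Xi=\sum_{\xi\in\{\pm1\}^s}\ \prod_{t=1}^s\frac{1+\xi_t\,b_t(\xi_1u_1+\ldots+\xi_tu_t)}{2}
\]
satisfies $\log\Xi\ge(1-\eps)\sum_t\omega_t\log(\eps^{11}/\omega_t)$.
\end{lemma}

\begin{proof}
All $u_t$ are nonzero. By Hadamard's inequality, applied to each basis, the function $M\mapsto\sum\omega_t\log|Mu_t|-\vartheta\log|\det M|$ is bounded below on $\mathrm{GL}_d(\R)$. After a linear change of coordinates, its value at the identity is within $\sum\omega_t\log2$ of its infimum. Thus
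\begin{equation}\label{barthe}
\sum_t\omega_t\log\frac{2|Mu_t|}{|u_t|}\ge\vartheta\log|\det M|\qquad\text{for all}\quad M\in\mathrm{GL}_d(\R).
\end{equation}
Renumber so that $|u_1|\le\ldots\le|u_s|$. Put $\gamma=\eps^3/10$ and $\ell_0=\eps\gamma/2$, and let $\psi(y)$ be the point of $[-1/\eps,1/\eps]$ nearest to $y\in\R$.

We construct recursively the functions $b_t$, random vectors $a_t=\xi_1u_1+\ldots+\xi_tu_t$, and deterministic matrices $I=B_1\preceq B_2\preceq\ldots$ such that
\begin{equation}\label{moment}
\E\,a_{t-1}a_{t-1}^{\top}\preceq Q_t:=(|u_t|/\ell_0)^2B_t .
\end{equation}
This holds for $t=1$, as $a_0=0$. Given \eqref{moment}, put
\[
\ell_t=(u_t^\top Q_t^{-1}u_t)^{1/2}\le\ell_0,\qquad y_t(a)=u_t^\top Q_t^{-1}a/\ell_t,\qquad b_t=\gamma\,\psi\circ y_t .
\]
Then $|b_t|\le\eps^2/10$, $y_t(u_t)=\ell_t$ and $\E\,y_t(a_{t-1})^2\le1$. Given $\xi_1,\ldots,\xi_{t-1}$, with $a_{t-1}=a$, let $\xi_t$ take the value $\xi\in\{\pm1\}$ with probability
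\[
\frac{1+\xi\,b_t(a+\xi u_t)}{2\zeta_t(a)},\qquad\text{where}\quad\zeta_t(a)=1+\frac{b_t(a+u_t)-b_t(a-u_t)}2\ge1 .
\]
Since $\psi$ is odd and $1$-Lipschitz,
\[
\bigl|\E(\xi_t\mid a_{t-1}=a)\bigr|=\frac{|b_t(a+u_t)+b_t(a-u_t)|}{2\zeta_t(a)}\le\gamma|y_t(a)| .
\]
Let $q=\E\,\xi_ta_{t-1}$. The Cauchy--Schwarz inequality gives $(x^\top q)^2\le\gamma^2x^\top Q_tx$ for all $x$, whence $q^\top Q_t^{-1}q\le\gamma^2$. Now
\[
\E\,a_ta_t^\top-\E\,a_{t-1}a_{t-1}^\top=u_tu_t^\top+u_tq^\top+qu_t^\top\preceq P_t:=\Bigl(1+\frac\gamma{\ell_t}\Bigr)u_tu_t^\top+\frac{\ell_t}\gamma qq^\top .
\]
Put $B_{t+1}=B_t+(\ell_0/|u_t|)^2P_t$. If $t<s$, then \eqref{moment} holds for $t+1$, because $|u_{t+1}|\ge|u_t|$. This completes the construction.

Let $\Lambda=\gamma(\ell_1+\ldots+\ell_s)$. We have $\zeta_t(a)=1+\gamma\ell_t$ whenever $|y_t(a)|\le1/\eps-1$. By Chebyshev's inequality, this holds for $a=a_{t-1}$ with probability at least $1-\eps/8$. Since $\Xi=\E\prod_t\zeta_t(a_{t-1})$, Jensen's inequality yields
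\begin{equation}\label{xi}
\log\Xi\ge(1-\eps/8)\sum_t\log(1+\gamma\ell_t)\ge(1-\eps/4)\Lambda .
\end{equation}

It remains to bound $\Lambda$ from below. With $B=B_{s+1}$ we have
\[
0\le\tfrac12\log\det B\le\tfrac12\sum_t\tr(Q_t^{-1}P_t)\le\tfrac12\sum_t(\ell_t^2+2\gamma\ell_t)\le(1+\eps/4)\Lambda .
\]
As $B_t\preceq B$, we also have $\ell_t\ge\ell_0|B^{-1/2}u_t|/|u_t|$. So \eqref{barthe}, with $M=B^{-1/2}$, gives
\[
\sum_t\omega_t\log(2\ell_t/\ell_0)\ge-(1+\eps/4)\Lambda .
\]
Apply the inequality $x\ge\omega_t\log(x/\omega_t)$ with $x=\eps\gamma\ell_t/2$ and sum over $t$. This gives
\[
\frac\eps2\Lambda\ge\sum_t\omega_t\log\frac{\eps\gamma\ell_0}{4\omega_t}-(1+\eps/4)\Lambda .
\]
Here $\eps\gamma\ell_0/4=\eps^8/800\ge\eps^{11}$. Since $1-\eps/4\ge(1-\eps)(1+3\eps/4)$, the assertion follows from \eqref{xi}.
\end{proof}

\section{On the Structure of the Minimizing Valuations}\label{4}

In this section and the next we fix $0<\eps\le1/10$ and put
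\[
\alpha=\frac1{2+\eps},\qquad h=\min_{\tau\ge0}\bigl(\alpha\tau+\log(1+e^{-\tau})\bigr)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha).
\]
Since $\log2-h\ge2(\frac12-\alpha)^2\ge\eps^2/10$, we have
\begin{equation}\label{bias}
e^{-h}\ge\tfrac12(1+\eps^2/10).
\end{equation}

Let $V$ be a finite-dimensional space of regular functions on a torus $X$, and let $v\in\V(X)$. Put $V^{>\lambda}=\{f\in V\mid v(f)>\lambda\}$ and
\begin{equation}\label{phi}
\Phi(V,v)=\int_{\R}\dim(V/V^{>\lambda})\,e^{-\lambda}\,d\lambda .
\end{equation}
Every basis $(f_j)$ of $V$ satisfies $\sum e^{-v(f_j)}\ge\Phi(V,v)$. Equality holds if the basis is {\it adapted} to $v$, that is, if it contains a basis of each $V^{>\lambda}$. The values of $v$ on an adapted basis determine $v$ on $V$. Any two valuations have a common adapted basis, as any two flags of subspaces do.

\begin{definition}
Let $S=g_1\cdot\ldots\cdot g_l$ be a sequence over an abelian group $G$, and let $X=(\C^*)^l$. Let $R$ be the span of the monomials $z^J=\prod_{i\in J}z_i$ with $J\subset[1,l]$. For $g\in G$, let $R_g=R_g(S)$ be the span of those $z^J$ with $\sigma(S_J)=g$. We define
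\[
\rho(S,v)=e^{\alpha A(v)-hl}\sum_{g\in G}\Phi(R_g,v)\qquad\text{and}\qquad\rho(S)=\inf_{v\in\V(X)}\rho(S,v).
\]
A valuation attaining the infimum is a {\it minimizer}. A basis of $R$ is {\it homogeneous} if it is a union of bases of the $R_g$, and it is called adapted to $v$ if each of these is.
\end{definition}

The empty sequence has $\rho=1$. In general,
\begin{equation}\label{beta}
\log\rho(S)+hl=\inf_{f,v}\beta(f,v),\qquad\text{where}\quad\beta(f,v)=\alpha A(v)+\log\sum_je^{-v(f_j)}
\end{equation}
and $f=(f_j)$ runs over the homogeneous bases. Consequently,
\begin{equation}\label{hom}
\rho(\varphi(S))\le\rho(S)\qquad\text{for every homomorphism }\varphi\text{ on }G,
\end{equation}
because a basis which is homogeneous for $S$ is homogeneous for $\varphi(S)$. Note also that $\min_jv(f_j)=0$ for all $f$ and $v$, since $1\in R$.

\begin{lemma}\label{min}\
\begin{enumerate}
\item A minimizer exists.
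\item Let $v$ be a minimizer, let $f$ be a homogeneous basis adapted to $v$, and put
\[
p_j=\frac{e^{-v(f_j)}}{\sum_ie^{-v(f_i)}},\qquad D=\frac1\alpha\sum_jp_j\dv f_j .
\]
Then $D$ is log canonical at $\one$, and $v(D)=A(v)$.
\item Any two minimizers agree on every $R_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $l\ge1$.

1. Fix $f$, and let $\mathfrak m$ be the ideal of $\one$. Take a log resolution $\mu$ of $\mathfrak m\cdot\prod f_j$, with simple normal crossing divisor $\sum E_i$. For $v\in\V(X)$ put $x_i=v(E_i)$. Then the intersection of the $E_i$ with $x_i>0$ meets $\mu^{-1}(\one)$, and
\[
v(f_j)=\sum_ix_i\ord_{E_i}(f_j),\qquad A(v)\ge\sum_ix_iA(\ord_{E_i}).
\]
Conversely, every $x\ge0$ with this intersection property comes from a monomial valuation in $\V(X)$, for which the last inequality is an equality. Thus $\inf_v\beta(f,v)$ is the infimum of a continuous function of $x$ on a finite union of closed orthants. This function is at least $\alpha\sum x_i$, so the infimum is attained.

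The minimum depends only on the integers $A(\ord_{E_i})$, $\ord_{E_i}(f_j)$ and $\ord_{E_i}(\mathfrak m)$, and on which intersections of the $E_i$ are nonempty. The homogeneous bases form an algebraic variety. By resolution of the universal family, generic smoothness and noetherian induction, it has a finite stratification such that these data can be taken constant on each stratum. Hence $\min_v\beta(f,v)$ takes only finitely many values, and the infimum in \eqref{beta} is attained.

\smallskip
2. The pair $(f,v)$ minimizes $\beta$. Let $v'\in\V(X)$ and $t>0$. Applying Lemma \ref{add} to $v$ and $tv'$ and letting $\eta\to0$, we get
\[
\beta(f,v)\le\alpha A(v)+t\alpha A(v')+\log\sum_je^{-v(f_j)-tv'(f_j)} .
\]
Equality holds at $t=0$, and the derivative there is $\alpha(A(v')-v'(D))$. Thus $v'(D)\le A(v')$. The function $t\mapsto\beta(f,tv)$ has a minimum at $t=1$, and differentiation gives $v(D)=A(v)$.

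\smallskip
3. Let $f$ be a homogeneous basis adapted to two minimizers $v$ and $v'$, with weights $p_j$ and $p_j'$. By 2 and Gibbs' inequality,
\[
\beta(f,v')\ge\sum_jp_jv'(f_j)+\log\sum_je^{-v'(f_j)}=-\sum_jp_j\log p_j'\ge-\sum_jp_j\log p_j=\beta(f,v).
\]
Equality holds throughout, so $p=p'$. Hence $v(f_j)-v'(f_j)$ does not depend on $j$. It is zero, because $\min_jv(f_j)=\min_jv'(f_j)=0$.
\end{proof}

The following proposition lifts every sequence to one with property (a), without increasing $\rho$.

\begin{proposition}\label{lift}
Let $S=g_1\cdot\ldots\cdot g_l$ be a sequence over an abelian group $G$. Then there are $d\ge0$ and generators $u_1,\ldots,u_l$ of $\Z^d$ such that $\widetilde S=\prod_i(g_i,u_i)$ has the following properties.
\begin{enumerate}
\item $\rho(\widetilde S)=\rho(S)$.
\item If $(g,u)$ lies in the group generated by the terms of $\widetilde S$ and $u\in\sum[\eps,1-\eps]u_i$, then $(g,u)\in\Sigma_0(\widetilde S)$.
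\end{enumerate}
\end{proposition}

\begin{proof}
Let $v$ be a minimizer. The torus $X$ acts on each $R_g$ by $f(z)\mapsto f(xz)$. Let $H\subset X$ be the closed subgroup which stabilizes all the subspaces $R_g^{>\lambda}$, and let $M\subset\Z^l$ be the lattice of characters which are trivial on $H$. Let
\[
\pi\colon\Z^l\to(\Z^l/M)/\text{torsion}\cong\Z^d
\]
be the natural map, and let $u_i$ be the image of the $i$th unit vector. The real-linear extension of $\pi$ has kernel $M_\R=M\otimes\R$.

Let $L=\{y\in\Z^l\mid\sum y_ig_i=0\}$. The annihilator of $L$ in $X$ acts on each $R_g$ by scalars, so it lies in $H$. Therefore $M\subset L$.

As $H$ is diagonalizable, there is a homogeneous basis $f$ which is adapted to $v$ and consists of eigenvectors of $H$. The exponents occurring in $f_j$ lie in a single coset $y_j+M$. Hence $f$ is also homogeneous for $\widetilde S$, and 1 follows from \eqref{beta} and \eqref{hom}. Let $p_j$ and $D$ be as in Lemma \ref{min}.2. We need two assertions, both of which come from uniqueness.

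\begin{enumerate}
\item[{\bf A1.}] The centre of $v$ is contained in $H$.
\item[{\bf A2.}] $\sum_jp_j\pi(y_j)=\frac12(u_1+\ldots+u_l)$.
\end{enumerate}

{\it Proof of} {\bf A1}. Let $x$ be a point of the centre. Then $F\mapsto v(F(x^{-1}z))$ belongs to $\V(X)$. It has the same log discrepancy as $v$ and the same values $\Phi(R_g,\cdot)$, so it is a minimizer. By Lemma \ref{min}.3, it agrees with $v$ on each $R_g$. Thus $x\in H$.

\smallskip
{\it Proof of} {\bf A2}. Put $F^*=z_1\cdots z_l\,F(z_1^{-1},\ldots,z_l^{-1})$. This operation maps $R_g$ onto $R_{\sigma(S)-g}$. Hence the valuation $F\mapsto v(F(z^{-1}))=v(F^*)$ is a minimizer, and so $v(F^*)=v(F)$ on each $R_g$. It follows that $\Phi(R_a(\widetilde S),v)$ is unchanged when $a\in G\oplus\Z^d$ is replaced by $\sigma(\widetilde S)-a$. The sum of the $p_j$ with $f_j\in R_a(\widetilde S)$ is proportional to this number, which gives {\bf A2}.

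\smallskip
Put $P=\alpha^{-1}\sum_jp_j\Newt(f_j)\subset[0,2+\eps]^l$. We claim that every translate of $P$ which lies in $M_\R$ meets $M$. This is clear if $M=0$. Otherwise let $Y=X/H$, the torus with character lattice $M$. Each $z^{-y_j}f_j$ is a regular function on $Y$, and $D$ is the pullback of
\[
D_Y=\alpha^{-1}\sum_jp_j\dv(z^{-y_j}f_j).
\]
So $D_Y$ is log canonical at $\one$. By {\bf A1}, the restriction $w$ of $v$ to $\C(Y)$ has centre $\{\one\}$. Lemmas \ref{restrict} and \ref{min}.2 give
\[
A(w)\le A(v)=v(D)=w(D_Y)\le A(w).
\]
The claim now follows from Lemma \ref{toric}.

To prove 2, write $(g,u)=\sum n_i(g_i,u_i)$ with $n\in\Z^l$, and $u=\pi(x)$ with $x\in[\eps,1-\eps]^l$. Consider
\[
Q=P+x-(1+\eps/2)(1,\ldots,1)\ \subset\ (-1,2)^l .
\]
By {\bf A2}, the map $\pi$ has the constant value $u=\pi(n)$ on $Q$. Hence $Q-n\subset M_\R$, and there is $m\in M$ with $n+m\in Q$. Being integral, $n+m$ lies in $\{0,1\}^l$. Since $m\in L$ and $\pi(m)=0$, it represents $(g,u)$ as a subsum of $\widetilde S$.
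\end{proof}

\section{Proof of the Theorem}\label{5}

We prove a weighted statement, which is needed for the Corollary. The Theorem is the case $\omega_1=\ldots=\omega_l=1/k$.

\begin{theorem}\label{weighted}
Let $S=g_1\cdot\ldots\cdot g_l$ be a nonempty sequence over an abelian group $G$, let $\omega_1,\ldots,\omega_l>0$, and put $\kappa_i=(1-\eps)\omega_i\log(\eps^{11}/\omega_i)$. Then there are $J\subset[1,l]$, $d\ge0$ and $u_i\in\Z^d$ $(i\in J)$ which satisfy {\rm(a)} and
\begin{itemize}
\item[(b$'$)] $\sum_{i\in J,\,u_i\notin W}\omega_i>\codim W$ for every proper subspace $W\subset\R^d$,
\item[(c$'$)] $(1-\eps)\,d\log(\eps^{11}/\max_i\omega_i)+\sum_{i\notin J}\kappa_i\le\log|\Sigma_0(S)|$.
\end{itemize}
\end{theorem}

CLAIM A bounds $\rho$ from above, and CLAIMS B and C bound its growth from below. We then choose $J$ and verify (b$'$) and (c$'$) in CLAIM D.

\medskip
\centerline{{\bf CLAIM A:} \ $\rho(S)\le|\Sigma_0(S)|$.}

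\begin{proof}
Let $\tau$ attain the minimum defining $h$, and let $v$ be $\tau$ times the order of vanishing at $\one$. Then $A(v)=\tau l$. The basis of $R$ formed by the products $\prod_{i\in J}(z_i-1)$ shows that $\Phi(R,v)\le(1+e^{-\tau})^l$. By \eqref{phi}, we have $\Phi(R_g,v)\le\Phi(R,v)$. Finally, exactly $|\Sigma_0(S)|$ of the spaces $R_g$ are nonzero.
\end{proof}

\noindent{\bf CLAIM B:} {\it Let $X=Y\times\C^*$ be a torus with last coordinate $z$, let $v\in\V(X)$, and let $w$ be its restriction to $\C(Y)$. Let $V_0$ and $V_1$ be finite-dimensional spaces of regular functions on $Y$. If $|b|\le\eps^2/10$, then
\[
e^{\alpha A(v)-h}\,\Phi(V_0\oplus zV_1,v)\ge e^{\alpha A(w)}\Bigl(\frac{1-b}2\Phi(V_0,w)+\frac{1+b}2\Phi(V_1,w)\Bigr).
\]
In particular, $1\le\rho(T')\le\rho(T)$ whenever $T'$ is a subsequence of a sequence $T$.}

\begin{proof}
Put $V=V_0\oplus zV_1$ and $\tau=A(v)-A(w)\ge0$. For $f_0\in V_0$ and $f_1\in V_1$, we have
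\[
v(f_0+zf_1)\le\min\{w(f_0),w(f_1)\}+\tau .
\]
Indeed, if $w(f_0)\ne w(f_1)$, then the left side equals the minimum. If they are equal and $f_1\neq 0$, apply Lemma \ref{restrict} with $c=-f_0/f_1$.

Projecting $V^{>\lambda}$ to either summand, we obtain
\[
\dim V^{>\lambda}\le\dim V_i^{>\lambda}+\dim V_{1-i}^{>\lambda-\tau}\qquad\text{for}\quad i\in\{0,1\}.
\]
Let $m\le m'$ be the two numbers $\Phi(V_i,w)$. Then \eqref{phi} gives
\[
\Phi(V,v)\ge m'+e^{-\tau}m=(1+e^{-\tau})m+(m'-m).
\]
By the definition of $h$ and by \eqref{bias},
\[
e^{\alpha\tau-h}\Phi(V,v)\ge m+e^{-h}(m'-m)\ge m+\frac{1+|b|}2(m'-m),
\]
which proves the inequality. For the last assertion, add one term $g'$ at a time. Use $R_g(Tg')=R_g(T)\oplus zR_{g-g'}(T)$ with $b=0$, and sum over $g$.
\end{proof}

\noindent{\bf CLAIM C:} {\it Let $u_1,\ldots,u_s\in\Z^d$ and $c_1,\ldots,c_s>0$ satisfy the hypotheses of Lemma \ref{walk}, with $c$ in place of $\omega$. Let $T$ be a sequence over $G=G\oplus\{0\}$, let $g'_1,\ldots,g'_s\in G$, and put $U=T\prod_t(g'_t,u_t)$. Then}
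\[
\log\rho(U)\ge\log\rho(T)+(1-\eps)\sum_tc_t\log(\eps^{11}/c_t).
\]

\begin{proof}
Take the numbering, the functions $b_t$ and the sum $\Xi$ from Lemma \ref{walk}, and put $U_t=T\prod_{i\le t}(g'_i,u_i)$. Let $v\in\V((\C^*)^{|U|})$, and let $v_t$ be its restriction to the variables of $U_t$. For $a\in\Z^d$ put
\[
\phi_t(a)=e^{\alpha A(v_t)-h|U_t|}\sum\Phi\bigl(R_{(g,u)}(U_t),v_t\bigr),
\]
where the sum is over all $(g,u)$ with $2u-(u_1+\ldots+u_t)=a$. We have
\[
R_{(g,u)}(U_t)=R_{(g,u)}(U_{t-1})\oplus z\,R_{(g-g'_t,\,u-u_t)}(U_{t-1}),
\]
where $z$ is the new variable. So CLAIM B, with $b=b_t(a)$, gives
\[
\phi_t(a)\ge\sum_{\xi=\pm1}\frac{1+\xi\,b_t(a)}2\,\phi_{t-1}(a-\xi u_t).
\]
By iteration, $\rho(U,v)=\sum_a\phi_s(a)\ge\Xi\,\phi_0(0)\ge\Xi\,\rho(T)$. As $v$ was arbitrary, the claim follows from Lemma \ref{walk}.
\end{proof}

Now choose $J\subset[1,l]$ minimizing
\[
F(J)=\log\rho(S_J)-\sum_{i\in J}\kappa_i,
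\]
with $|J|$ as small as possible. Apply Proposition \ref{lift} to $S_J$. It gives $d$ and vectors $u_i$ satisfying (a), and $\rho(\widetilde{S_J})=\rho(S_J)$.

\medskip
\centerline{{\bf CLAIM D:} \ Properties (b$'$) and (c$'$) hold.}

\begin{proof}
For $d=0$, property (b$'$) is vacuous. For $d\ge1$, choose a proper subspace $W$ minimizing
\[
\vartheta=\frac1{\codim W}\sum_{i\in I}\omega_i,\qquad\text{where}\quad I=\{i\in J\mid u_i\notin W\}.
\]
The set $I$ is nonempty, as the $u_i$ span $\R^d$. By minimality, $W$ is spanned by the $u_i$ which it contains. Thus $\Z^d/(W\cap\Z^d)\cong\Z^{d'}$ with $d'=\codim W$. Let $u_i'$ be the image of $u_i$ in this group.

By the choice of $W$, the family $(u_i')_{i\in I}$ with the weights $\omega_i/\vartheta$ satisfies the hypothesis of Lemma \ref{cover}.1. These weights have sum $d'$, so they themselves form a point of the base polytope. Suppose that $\vartheta\le1$. Since $u_i'=0$ for $i\in J\setminus I$, we obtain from \eqref{hom} and CLAIM C that
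\[
\log\rho(S_J)=\log\rho(\widetilde{S_J})\ge\log\rho\Bigl(\prod_{i\in J}(g_i,u_i')\Bigr)\ge\log\rho(S_{J\setminus I})+\sum_{i\in I}\kappa_i .
\]
Thus $F(J\setminus I)\le F(J)$, contrary to the choice of $J$. So $\vartheta>1$, which is (b$'$).

Next we show that
\begin{equation}\label{dim}
\log\rho(S_J)\ge(1-\eps)\,d\log(\eps^{11}/\max_i\omega_i).
\end{equation}
For $d=0$ this follows from CLAIM B. For $d\ge1$, property (b$'$) and Lemma \ref{cover}.1 give a point $c$ of the base polytope of $(u_i)_{i\in J}$ with $c_i\le\omega_i$. Apply CLAIM C, with $T$ empty, to the subsequence of $\widetilde{S_J}$ on which $c_i>0$. Since $\sum c_i=d$, the monotonicity in CLAIM B gives \eqref{dim}.

Finally, $F(J)\le F([1,l])$ and CLAIM A give
\[
\log\rho(S_J)+\sum_{i\notin J}\kappa_i\le\log\rho(S)\le\log|\Sigma_0(S)| .
\]
Together with \eqref{dim}, this is (c$'$). The proof of Theorem \ref{weighted} is complete.
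\end{proof}

\begin{remark}\label{sharp}
The bound (c) is asymptotically best possible. Let $k$ be an integer and $S=(e_1\cdot\ldots\cdot e_r)^k$, where $(e_1,\ldots,e_r)$ is a basis of $G=\Z^r$. Suppose that $J$ and the $u_i$ satisfy (a) and (b). By Lemma \ref{cover}.2, some point of $\Gamma$ lies over the zonotope in (a). Since there are only finitely many subsums, (a) forces $\Gamma\cap G=0$. Hence $d\ge r'$, where $r'$ is the number of $e_j$ occurring in $S_J$. As $l-|J|\ge k(r-r')$, we get
\[
d+\frac{l-|J|}k\ge r=\frac{\log|\Sigma_0(S)|}{\log(k+1)}\,.
\]
\end{remark}

\section{Proof of the Corollary}\label{6}

Call a nonempty sequence $T$ {\it complete} if $\Sigma_0(T)$ is a subgroup. All four statements follow from the next proposition.

\begin{proposition}\label{orders}
Let $0<\eps\le1/10$, let $S=g_1\cdot\ldots\cdot g_l$ be a sequence over an abelian group, and let $n_i\ge\max\{\ord(g_i),\eps^{-11}\}$ be real numbers. Put
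\[
w(S)=\sum_{i=1}^l\frac{\log(\eps^{11}n_i)}{n_i}\,.
\]
\begin{enumerate}
\item If $S$ has no complete subsequence, then $(1-3\eps)w(S)\le\log|\Sigma_0(S)|$.
\item If $S$ is zero-sum free, then $(1-4\eps)w(S)\le\log|\Sigma_0(S)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. We may assume that $l\ge 1$. Apply Theorem \ref{weighted} with $\omega_i=(1-2\eps)/n_i$, and put $o_i=\ord(g_i)$. By (b$'$), Lemma \ref{cover}.2 applies to the vectors $o_iu_i$. Since $o_i\omega_i\le1-2\eps$, it gives
\[
\sum_{i\in J}[\eps,1-\eps]u_i+\sum_{i\in J}\Z\,o_iu_i=\R^d .
\]
Now $(0,o_iu_i)=o_i(g_i,u_i)\in\Gamma$. So every element of $\Gamma$ can be moved over the zonotope in (a) without changing its first component. Thus $\Sigma_0(S_J)$ is the group generated by the terms of $S_J$. By hypothesis $J=\emptyset$, whence $d=0$, and (c$'$) gives the assertion.

\smallskip
2. We use induction on $l$. By 1, we may assume that $S$ has a complete subsequence. Let $T$ be a shortest one, and put $H=\Sigma_0(T)$, so that $|H|\ge2$. Each term contributes at most $\eps^{11}$ to $w$. Applying 1 to $T$ with one term removed, we get
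\[
(1-4\eps)w(T)\le(1-\eps)\log|H|+\eps^{11}\le\log|H| .
\]
The image $S'$ of $T^{-1}S$ modulo $H$ is zero-sum free, because a subsum in $H$ could be cancelled by a subsum of $T$. Moreover, $|\Sigma_0(S)|=|H|\,|\Sigma_0(S')|$. The induction hypothesis for $S'$, with the same $n_i$, finishes the proof.
\end{proof}

Now let $n$ be large and $\eps=1/\log n$. Then $n/2\ge\eps^{-11}$ and
\begin{equation}\label{est}
(1-4\eps)\log(\eps^{11}x)\ge(1-\delta_0)\log x\qquad\text{for all}\quad x\ge n,
\end{equation}
where $\delta_0=12\log\log n/\log n$. All implied constants below are absolute.

\smallskip
1. Let $S'$ be the image modulo $H$ of the $t$ terms outside $H$. Then $\Sigma_0(S')=\Sigma_0(S)/H$ has trivial stabilizer, and the terms of $S'$ are nonzero. So $S'$ has no complete subsequence, and Proposition \ref{orders}.1, with all $n_i=n$, gives the first inequality. Proposition \ref{orders}.2 gives the second.

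\smallskip
2. Apply the second inequality of 1 to a zero-sum free sequence of length $\mathsf D(G)-1$, and use $|\Sigma_0(S)|\le|G|$ and $|G|\ge n$.

\smallskip
3. Remove one term, and suppose that $t$ of the remaining terms have order less than $n$. Take $n_i=n/2$ for these terms and $n_i=n$ for the others. For large $n$, a term of the first kind contributes at least $3/2$ times as much to $w$ as a term of the second kind. Hence Proposition \ref{orders}.2 and \eqref{est} give
\[
(1-\delta_0)\frac{\log n}n\Bigl(r(n-1)+\frac t2\Bigr)\le r\log n,
\]
and so $t+1=O(\delta_0rn)$.

\smallskip
4. Taking $p_j-1$ copies of a generator of each summand gives the lower bound. Let $S=g_1\cdot\ldots\cdot g_l$ be zero-sum free, and put $n_i=\ord(g_i)\ge n$. For $x\ge n$, the terms with $n_i\le x$ lie in $\bigoplus_{p_j\le x}C_{p_j}$. By Proposition \ref{orders}.2 and \eqref{est},
\[
(1-\delta_0)\sum_{n_i\le x}\frac{\log n_i}{n_i}\le\sum_{p_j\le x}\log p_j .
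\]
Integration against $dx/(x\log^2x)$ over $[n,\infty)$ gives $(1-\delta_0)\sum_i1/n_i\le s$. \qed

\end{document}
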